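# The Eyring–Kramers law without a Gibbs measure, for lattice chains and diffusions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute, to all orders in the small parameter, the escape rate of a non-reversible lattice Markov chain or elliptic diffusion from a stable equilibrium or limit cycle, through saddle points or saddle cycles. We assume nothing about the invariant measure or the regularity of the quasipotential. The optimal paths need not be unique or nondegenerate. As a special case we prove the formula derived formally by Bouchet and Reygner.

## 1. Introduction

### 1.1 The problem and earlier results

Klein and Rosenberger [13] developed Agmon estimates for difference operators in order to obtain sharp asymptotics for metastable Markov chains. Their theory, completed in [14], is self-adjoint and so concerns reversible chains. Without reversibility, Freidlin–Wentzell theory [10] gives the exponential order of the escape time, and Day [6] proved an exponential limit law. The problem is to find the prefactor. The following results are known.

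* **Reversible processes.** Sharp prefactors are due to Bovier, Eckhoff, Gayrard and Klein [5], and complete expansions for diffusions to Helffer, Klein and Nier [11]. For the lattice see also [8, 14].
* **Non-reversible processes with an explicit Gibbs invariant measure.** Landim and Seo [16] treated a class of lattice chains. For diffusions see [3, 15, 17, 18].
* **No Gibbs measure.** Maier and Stein [21] and Bouchet and Reygner [4] derived formulas formally. Le Peutrec, Michel and Nectoux [19] proved a complete expansion for diffusions with a globally smooth quasipotential, in a domain with non-characteristic boundary. They leave open the case of a saddle, near which the invariant measure is hard to control.
* **Escape through a periodic orbit.** Berglund and Gentz [2] described the exit location in two dimensions, with the rate known at logarithmic precision. Berglund [1] found the prefactor for exponentially slow periodic forcing. Maier and Stein [20] predicted a generic prefactor $\varepsilon^bG(|\log\varepsilon|)$ with $G$ oscillating periodically.

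We treat escape through saddle points and saddle cycles in every dimension, without a Gibbs measure.

### 1.2 Setting

Let $X_t$ be the Markov process on $\varepsilon\mathbb Z^d$ or on $\mathbb R^d$ with generator, respectively,

$$Lf(x)=\varepsilon^{-1}\sum_{\gamma\in\Gamma}r_\gamma(x,\varepsilon)\big(f(x+\varepsilon\gamma)-f(x)\big),\tag{J}$$

$$Lf(x)=\varepsilon\operatorname{tr}\big(a(x,\varepsilon)\nabla^2f\big)+b(x,\varepsilon)\cdot\nabla f.\tag{D}$$

The finite set $\Gamma$ generates $\mathbb Z^d$ as a semigroup. The coefficients are smooth on $\mathbb R^d\times[0,1]$ and bounded with all derivatives, and $r_\gamma\ge c>0$, $a\ge c\,\mathrm{Id}$. We observe $X$ in a bounded set, so the global bounds can be arranged by changing the coefficients far away.

Write the symbol $\sum r_\gamma(e^{\gamma\cdot p}-1)$, respectively $p\cdot ap+b\cdot p$, as $H+\varepsilon H^1+O(\varepsilon^2)$. The limiting drift is $b(x)=H_p(x,0)$. Let $\Lambda(x,\cdot)\ge0$ be the Legendre transform of $H(x,\cdot)$. The *action* of a path is $\int\Lambda(x,\dot x)\,dt$. Let $I(x,y)$ be the infimum of the action over paths of any duration from $x$ to $y$.

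Let $D$ be a bounded open set whose complement is a finite disjoint union of closed *targets* $T_i$. Write $\tau_G$ for the exit time from a set $G$, and $\tau=\tau_D$. Let $M\subset D$ be a hyperbolic attracting equilibrium or periodic orbit of $b$, and let $n=\dim M\in\{0,1\}$. Let $\mathcal B$ be the set of points whose forward orbit stays in $D$ and converges to $M$. Put

$$V=I(M,\cdot),\qquad \Delta=\min_{\partial\mathcal B}V,\qquad Z=\{x\in\partial\mathcal B:V(x)=\Delta\}.$$

**(H1) Escape occurs through saddles.** The set $Z$ is a finite union of hyperbolic equilibria or periodic orbits $\sigma\subset D$, each with exactly one unstable eigenvalue or multiplier. For each $\sigma$, the unstable manifold minus $\sigma$ has two components. The *inner* one lies in $\mathcal B$. Every orbit of the *outer* one enters the interior of a target $T_{i(\sigma)}$ before meeting any other target.

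**(H2) There is no other trap.** The points whose forward orbit converges to $M$ or leaves $\overline D$ are dense.

An *instanton* is a path $\rho:\mathbb R\to\mathbb R^d$ of action $\Delta$ that tends to $M$ at $-\infty$ and to $Z$ at $+\infty$. We identify time shifts. Let $K$ be the union of $M$ and all instantons.

The rate is expressed through three objects, whose properties are proved in Sections 2 and 3.

**The forward amplitude.** The function $V$ is smooth near $K$. With $H^1$ and the derivatives of $H$ evaluated at $(x,\nabla V)$, put

$$v=H_p,\qquad F=\operatorname{tr}H_{xp}+\tfrac12\operatorname{tr}(H_{pp}\nabla^2V)-H^1 .$$

Define $A>0$ by

$$v\cdot\nabla A=-FA,\qquad \int_M \frac{A}{\sqrt{\det'\nabla^2V}}=1 .$$

Here $\det'$ is the product of the nonzero eigenvalues. The integral is with respect to arc length if $n=1$, and is evaluation if $n=0$.

**The backward amplitude.** Near each $\sigma$ there is a smooth function $\ell$ with $\nabla\ell\neq0$ and $\mathcal B=\{\ell>0\}$, such that $\{p=-\ell\nabla\ell\}$ is the local stable manifold of $\sigma\times\{0\}$ for the Hamiltonian flow in $\{H=0\}$. Evaluating now at $(x,-\ell\nabla\ell)$, put

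$$v_\sigma=H_p,\qquad F_\sigma=\tfrac12\operatorname{tr}\big(H_{pp}\nabla^2(\ell^2/2)\big)-H^1 .$$

Define $B>0$ on $\{\ell>0\}$ by $v_\sigma\cdot\nabla B=F_\sigma B$ and $\ell B\to1$ at $\sigma$. Also put $\lambda(x)=\frac12H_{pp}(x,0)\nabla\ell\cdot\nabla\ell$.

**The phase.** Near $\sigma$, the function $S=V+\ell^2/2-\Delta$ is nonnegative, and its zeros in $\{V<\Delta\}$ are exactly the points of $K$. Fix a level $V_2<\Delta$ close to $\Delta$. Let $\Sigma_\sigma$ be a small neighbourhood, in the hypersurface $\{V=V_2\}$, of the zeros of $S$ on that hypersurface.

### 1.3 Results

**Theorem A.** *Assume (H1) and (H2). There are functions $m_\sigma\in C_c^\infty(\Sigma_\sigma\times[0,\varepsilon_0])$, with*

$$m_\sigma(y,0)=AB\,\frac{v\cdot\nabla V}{|\nabla V|}>0\quad\text{where }S(y)=0,$$

*for which the following holds. Put*

$$k_\sigma=\frac{(2\pi\varepsilon)^{(n+1-d)/2}}{2\pi}\,e^{-\Delta/\varepsilon}\int_{\Sigma_\sigma}m_\sigma(y,\varepsilon)\,e^{-S(y)/\varepsilon}\,dy,\qquad k=\sum_\sigma k_\sigma .\tag{1}$$

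*Then, uniformly for starting points $x$ in compact subsets of $\mathcal B$:*

1. *$k\,\mathbb E_x\tau=1+O(\varepsilon^\infty)$, and $k\tau$ converges in law to an exponential variable of mean one. The principal Dirichlet eigenvalue of $-L$ in $D$ is $k(1+O(\varepsilon^\infty))$.*
2. *$\mathbb P_x(X_\tau\in T_i)=k^{-1}\sum_{i(\sigma)=i}k_\sigma+O(\varepsilon^\infty)$.*
3. *$k\,\mathbb E_x\tau_{\mathcal B}\to1/2$.*

Call an instanton *nondegenerate* if $\nabla^2S(\rho_t)$ has rank $d-1$ for large $t$. Equivalently, the Hamiltonian unstable manifold of $M$ and stable manifold of $\sigma$ meet transversally along it in $\{H=0\}$.

**Theorem B.** *Assume (H1) and (H2). If all instantons are nondegenerate, there are finitely many of them, and $k$ has a complete asymptotic expansion*

$$k\sim(2\pi\varepsilon)^{n/2}e^{-\Delta/\varepsilon}\Big(\sum_\rho\kappa_\rho+c_1\varepsilon+c_2\varepsilon^2+\cdots\Big),$$

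*where*

$$\kappa_\rho=\lim_{t\to+\infty}\frac{\lambda A}{2\pi\sqrt{|\det(\nabla^2V+\ell\,\nabla^2\ell)|}}(\rho_t)\in(0,\infty).\tag{2}$$

*Any system satisfying (H1) and (H2) can be turned into one with a single, nondegenerate instanton by an arbitrarily $C^\infty$-small perturbation that leaves $b$ unchanged.*

**Corollary C (the Bouchet–Reygner formula).** *Assume (H1) and (H2), with $M=\{x_0\}$, $Z=\{s\}$ and a single instanton $\rho$. Suppose that $\nabla^2V(\rho_t)$ tends to an invertible matrix $H_\star$ as $t\to+\infty$. Let $\lambda_+$ be the unstable eigenvalue of $Db(s)$. Then*

$$\mathbb E_x\tau=\frac{2\pi}{\lambda_+}\sqrt{\frac{|\det H_\star|}{\det\nabla^2V(x_0)}}\;\exp\Big(\int_{-\infty}^{\infty}F(\rho_t)\,dt\Big)\,e^{\Delta/\varepsilon}\,(1+O(\varepsilon)).$$

For (D) this is the formula of [4]. Section 8 explains the passage to transition times in all of $\mathbb R^d$. Formula (2) needs no limit $H_\star$, so it also covers the grazing instantons excluded in [4].

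As another example, consider a planar equilibrium whose basin is bounded by a hyperbolic repelling cycle. Both hypotheses hold when $D$ is a small neighbourhood of the closed basin. If the instantons are nondegenerate, then $e^{\Delta/\varepsilon}/\mathbb E_x\tau_{\mathcal B}$ converges to the positive constant $2\sum\kappa_\rho$. For elliptic noise, this rules out the oscillating prefactor predicted in [20].

We do not treat degenerate noise, vanishing jump rates, or saddles with several unstable directions.

### 1.4 Method

We never estimate the invariant measure near a saddle. A WKB solution of the forward equation is smooth along the instantons, short of the saddle. An approximate solution of the backward equation is smooth across the saddle. We pair the two at a fixed positive distance from the saddle, where both are valid.

This is a non-self-adjoint version of the Helffer–Sjöstrand interaction formula [12]. The error-function ansatz with a nonlinear phase $\ell$ follows [3]. Smoothness of $V$ along minimisers goes back to Day and Darden [7]. Errors are controlled by a pointwise Agmon estimate, with the logarithmically corrected weight of [12, 13], and by a coupling argument.

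Throughout, $c$ and $C$ are positive constants independent of $\varepsilon$, and $\varepsilon$ is small.

## 2. Geometry of the instantons

The Hamiltonian is superlinear in $p$, with $H_{pp}>0$ and $H(x,0)=0$. Hence $p$ is bounded on $\{H=0\}$, and on that set

$$p\cdot H_p\asymp|p|^2,\qquad |H_x|\le C|p|,\qquad H(x,(1-t)p)\le-ct(1-t)|p|^2\quad(0\le t\le1).\tag{3}$$

On a zero-energy Hamiltonian orbit the action density is $p\cdot H_p$. Gronwall's inequality therefore gives:

**(P)** On such an orbit $p$ vanishes either identically or nowhere. Moreover, $|p(t)|^2$ is at most $C$ times the action on any unit time interval containing $t$.

The function $I$ satisfies the triangle inequality and $I(x,y)\le C|x-y|$. Call $U$ *dominated* if $U(y)-U(x)\le I(x,y)$ for all $x,y$. Such a function is Lipschitz and satisfies $H(x,\nabla U)\le0$ almost everywhere. Put $J=I(\cdot,Z)$. Constants, $V$ and $-J$ are dominated, as are maxima of dominated functions. Also $V+J\ge\Delta$.

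**Lemma 1.** *Let $\mathcal C$ be a hyperbolic equilibrium or periodic orbit of $b$. The local unstable and stable manifolds of $\mathcal C\times\{0\}$ in $\{H=0\}$ are graphs $p=\nabla U^+$ and $p=-\nabla U^-$, with $U^\pm\ge0$ smooth. The function $U^+$ vanishes exactly on the local unstable manifold of $\mathcal C$ for $b$, with nondegenerate transverse Hessian. The same holds for $U^-$ and the stable manifold.*

*Proof.* The zero section is invariant and carries the flow of $b$. Along it, the linearised Hamiltonian equations give

$$\dot\xi=Db\,\xi+H_{pp}P,\qquad \dot P=-Db^{\mathsf T}P,\qquad \frac{d}{dt}(\xi\cdot P)=H_{pp}P\cdot P .$$

The triangular form shows that $\mathcal C\times\{0\}$ is hyperbolic (within its energy level, if it is periodic). Its stable manifold has dimension $d$.

A vector tangent to this manifold at $\mathcal C\times\{0\}$ evolves with $\xi$ bounded and $P\to0$. Hence

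$$\xi\cdot P(0)=-\int_0^\infty H_{pp}P\cdot P\,dt .$$

This is negative unless $P\equiv0$, in which case $\xi$ is tangent to the stable manifold for $b$. So no nonzero tangent vector is vertical, and the manifold is locally a graph.

The symplectic form is invariant and tends to zero on pairs of tangent vectors, so the graph is Lagrangian. It contains the stable manifold for $b$ in the zero section, and in particular it is exact. The displayed identity gives the sign and the kernel of $\nabla^2U^-$ on $\mathcal C$. Reverse time for $U^+$. ∎

Apply the lemma to $M$. We have $\Lambda(x,\dot x)\ge\nabla U^+\cdot\dot x$, with equality along the Hamiltonian unstable manifold. Hence $V=U^+$ near $M$, and $V>0$ off $M$.

Also $J>0$ on $\mathcal B$. Indeed, a path of very small action follows the flow into a small neighbourhood of $M$, and leaving a larger neighbourhood then costs a fixed amount.

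The *well* $\mathcal W=\{V<\Delta\}$ satisfies $\mathcal W\subset\mathcal B$ and $\overline{\mathcal W}\subset\mathcal B\cup Z$.

Now apply the lemma to $\sigma$. Its local stable manifold is a two-sided hypersurface. Orbits starting near $\sigma$ on either side follow the corresponding half of the unstable manifold, so by (H1) the set $\mathcal B$ is locally one of the two sides. We can therefore write $U^-=\ell^2/2$ with $\ell$ as in Section 1.2. The orbit $\sigma$ is a hyperbolic attractor of $v_\sigma$.

**Proposition 2.**

*(a) $K=\{x\in\mathcal W:V(x)+J(x)=\Delta\}$. The set $K\cup Z$ is compact, and an instanton exists.*

*(b) $V$ is smooth on an open set $\Omega$ with $K\subset\Omega\subset\mathcal W$. Backward orbits of $v$ stay in $\Omega$ and converge to $M$. Instantons are orbits of $v$. On $\Omega$ we have $H(x,\nabla V)=0$, and $|\nabla V|^2\asymp V$ locally uniformly.*

*(c) Near $\sigma$ we have $J\le\ell^2/2$, with equality on $K$. Hence $S\ge0$, and its zeros in $\mathcal W$ are the points of $K$.*

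*Proof.* Call a curve *calibrated* if its action on each interval equals the increment of $V$ (see [9]). A calibrated curve minimises the action with free duration, so it is the projection of a zero-energy Hamiltonian orbit. Where $V$ is differentiable, equality in Fenchel's inequality shows that its momentum is $\nabla V$.

Waiting on $M$ costs nothing. So $V(x)$ is the infimum of $V(\gamma(-1))$ plus the action, over paths $\gamma$ on $[-1,0]$ ending at $x$. By Tonelli's theorem the infimum is attained. Iterating, we obtain a calibrated curve on $(-\infty,0]$ ending at $x$.

Its action is finite, so $p\to0$ by (P). If $x\in\mathcal W$, its $\alpha$-limit set is then a compact $b$-invariant subset of $\mathcal B$, and so lies in $M$. In the same way, every $x$ starts a curve on $[0,\infty)$ whose action equals the decrease of $J$.

(a) On an instanton, $V$ is at most the past action and $J$ is at most the future action. Since $V+J\ge\Delta$, both are equalities. The instanton is thus calibrated, and by (P) the function $V$ increases strictly along it. This proves one inclusion.

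Conversely, let $x\in\mathcal W\setminus M$ with $V(x)+J(x)=\Delta$. Join the two curves constructed above. The inequality $V+J\ge\Delta$ forces the joined curve to be calibrated, with $V+J=\Delta$ along it. By (P) its momentum never vanishes, so $V$ increases strictly and stays below $\Delta$.

Its $\omega$-limit set is a compact $b$-invariant subset of $\overline{\mathcal W}$ on which $V\ge V(x)>0$. This set cannot meet $\mathcal B$, so it lies in $Z$. The curve is therefore an instanton.

Compactness of $K\cup Z$ follows from $J>0$ on $\mathcal B$. Every path from $M$ to $Z$ crosses the compact set $\{V=\Delta/2\}$, so $V+J$ takes the value $\Delta$ there. Hence an instanton exists.

(b) Let $x=\rho_0$ lie on an instanton, with momentum $p_0$. Any calibrated curve ending at $x$ can be continued by $\rho$, so it coincides with $\rho$. By compactness, the terminal momenta $p_y$ of backward calibrated curves ending at $y$ tend to $p_0$ as $y\to x$.

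Choose $t_0$ so that $V=U^+$ near $\rho_{-t_0}$. Let $\mathcal L$ be the image, under the time-$t_0$ Hamiltonian flow, of a small piece of the graph of $\nabla U^+$ near that point. Then $(y,p_y)\in\mathcal L$ for $y$ near $x$.

We claim that $\mathcal L$ has no vertical tangent at $(x,p_0)$. The curve $\rho|_{[-t_0,1]}$ locally minimises $U^+(\gamma(-t_0))+\int\Lambda$ subject to $\gamma(1)=\rho_1$. So its second variation $q$ is a nonnegative form on Lipschitz variations vanishing at time $1$.

Let $(\xi,P)$ solve the linearised equations with $P(-t_0)=\nabla^2U^+\xi(-t_0)$ and $\xi(0)=0$. Let $\hat\xi=\xi\mathbf 1_{[-t_0,0]}$. Integration by parts gives $q(\hat\xi,\xi')=P(0)\cdot\xi'(0)$ for every variation $\xi'$. Thus $q(\hat\xi,\hat\xi)=0$. As $q\ge0$, the variation $\hat\xi$ lies in the kernel of $q$, and so $P(0)=0$. This proves the claim.

Hence $\mathcal L$ is locally the graph of a smooth map, which equals $\nabla V$ almost everywhere. So $V$ is smooth near $x$.

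Let $\Omega$ consist of the points of $\mathcal W$ near which $V$ is smooth, and whose backward $v$-orbit stays among such points and tends to $M$. This set is open because $M$ repels for $v$. The estimate $|\nabla V|^2\asymp V$ follows from Lemma 1 near $M$ and from (P) elsewhere.

(c) The forward $v_\sigma$-orbit of $x$ has action $\ell(x)^2/2$, so $J\le\ell^2/2$. Let $x\in K$ be near $\sigma$. The rest of its instanton lies in $K\cap\{V\ge V(x)\}$, hence near $\sigma$, and has small momentum by (P). It therefore lies in the local Hamiltonian stable manifold, which gives equality. ∎

## 3. Two approximate solutions

**Lemma 3.** *Let $\mathcal C$ be a hyperbolic attracting equilibrium or periodic orbit of a smooth field $u$. Let $O$ be a forward invariant open neighbourhood attracted to $\mathcal C$. Write $\langle f\rangle$ for the time average on $\mathcal C$. For smooth $f,f_1$ on $O$:*

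*(a) $u\cdot\nabla g=f-\langle f\rangle$ has a smooth solution, unique up to a constant.*

*(b) If $\langle f_1\rangle>0$, then $(u\cdot\nabla-f_1)g=f$ has a smooth solution.*

*Proof.* Let $\varphi_t$ be the flow. Its time-one map, or its Poincaré map, is a local contraction in an adapted norm. This has two standard consequences. Each spatial derivative of $\varphi_t$ is locally bounded, uniformly in $t\ge0$. If $f|_{\mathcal C}=0$, then $f\circ\varphi_t\to0$ exponentially in every $C^j_{\rm loc}$.

For (a), solve the equation on $\mathcal C$ and subtract a smooth extension of the solution. This reduces to the case $f|_{\mathcal C}=0$, where $g=-\int_0^\infty f\circ\varphi_t\,dt$ works. For (b), use (a) to conjugate $f_1$ to the constant $\langle f_1\rangle$, and take $g=-\int_0^\infty e^{-\langle f_1\rangle t}f\circ\varphi_t\,dt$. ∎

In case (J), we let $L$ and its formal adjoint $L^*$ act also on functions on $\mathbb R^d$, by the same formulas. "Smooth in $(x,\varepsilon)$" includes $\varepsilon=0$.

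**Lemma 4.** *There is $A_\varepsilon$, smooth in $(x,\varepsilon)$ for $x\in\Omega$, with $A_0=A$, such that*

$$\mu=(2\pi\varepsilon)^{(n-d)/2}A_\varepsilon e^{-V/\varepsilon}$$

*satisfies $L^*\mu=O(\varepsilon^\infty)e^{-V/\varepsilon}$ locally uniformly. Moreover, $\int\chi\mu\,dx=1+O(\varepsilon^\infty)$ for every $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $M$.*

*Proof.* Taylor expansion and $H(x,\nabla V)=0$ give

$$e^{V/\varepsilon}L^*(ge^{-V/\varepsilon})=-(v\cdot\nabla+F)g+O(\varepsilon),\tag{4}$$

and the left side is smooth in $(x,\varepsilon)$.

By Lemma 3(a) for $-v$, there is $A>0$ with $(v\cdot\nabla+F)A=\langle F\rangle A$. Normalise it as in Section 1.2. By Laplace's method, $(2\pi\varepsilon)^{(n-d)/2}\chi Ae^{-V/\varepsilon}dx$ converges to a probability measure $\mu_M$ on $M$.

Integrate $L^*(\chi Ae^{-V/\varepsilon})$ against a smooth function $f$ and use (4). In the limit,

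$$\int b\cdot\nabla f\,d\mu_M=-\langle F\rangle\int f\,d\mu_M .$$

Taking $f=1$ gives $\langle F\rangle=0$. Then $\mu_M$ is invariant, so it is the time average.

Suppose that an approximation has residual $\varepsilon^j(f+O(\varepsilon))Ae^{-V/\varepsilon}$. The image under $L^*$ of a compactly supported function has integral zero, so $\langle f\rangle=0$. Solve $v\cdot\nabla g=f$ and add $\varepsilon^jAg$ to the amplitude. This improves the residual by one order.

Borel summation gives the first assertion. Dividing by the Laplace expansion of the mass gives the second. ∎

Near $\sigma$ put $E=\sqrt{\varepsilon/2\pi}\;e^{-\ell^2/2\varepsilon}$.

**Lemma 5.** *Near $\sigma$ we have $LE\le-cE$. There is $g$, smooth in $(x,\varepsilon)$, such that*

$$\tilde h=\frac1{\sqrt{2\pi}}\int_{\ell/\sqrt\varepsilon}^\infty e^{-t^2/2}dt+gE$$

*satisfies $L\tilde h=O(\varepsilon^\infty)E$. On $\{\ell>0\}$ we have $\tilde h=B_\varepsilon E$, where $B_\varepsilon$ is smooth in $(x,\varepsilon)$ and $B_0=B$.*

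*Proof.* As in (4),

$$E^{-1}L(gE)=(v_\sigma\cdot\nabla-F_\sigma)g+O(\varepsilon).\tag{5}$$

Since $H^1(x,0)=0$, we have $F_\sigma=\lambda>0$ on $\sigma$. This proves the first claim.

Let $h_0$ be the integral term in $\tilde h$. In case (J),

$$h_0(x+\varepsilon\gamma)-h_0(x)=-E(x)\int_0^{(\ell(x+\varepsilon\gamma)-\ell(x))/\varepsilon}e^{-\ell(x)t-\varepsilon t^2/2}\,dt .$$

In case (D), $\nabla h_0=-\varepsilon^{-1}E\nabla\ell$. In both cases $\varepsilon E^{-1}Lh_0$ is smooth in $(x,\varepsilon)$. At $\varepsilon=0$ and $\ell\ne0$ it equals $H(x,-\ell\nabla\ell)/\ell=0$. Hence $E^{-1}Lh_0$ is smooth in $(x,\varepsilon)$. We cancel it to all orders using (5), Lemma 3(b) and Borel summation.

For $\ell>0$,

$$B_\varepsilon=\int_0^\infty e^{-\ell t-\varepsilon t^2/2}dt+g .$$

So $B_0=1/\ell+g(\cdot,0)$, and by (5) it solves the equation for $B$. The ratio of two solutions is constant on orbits of $v_\sigma$, so the condition $\ell B\to1$ determines the solution. That condition also forces it to be positive. ∎

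Fix small disjoint tubular neighbourhoods $N_\sigma\Subset D\setminus M$, such that all the local statements above hold near $\overline{N_\sigma}$. Fix levels $V_1<V_2<V_3<\Delta$ such that

$$V<V_1\quad\text{on the compact set }K\setminus\textstyle\bigcup_\sigma N_\sigma .\tag{6}$$

## 4. Estimates at exponential precision

We use the standard exponential law of large numbers [10].

**(F)** For fixed $t_0,\delta>0$, the probability that $X$ deviates by more than $\delta$ during $[0,t_0]$ from the $b$-orbit of its starting point is at most $e^{-c/\varepsilon}$.

Taylor expansion gives

$$e^{-\phi/\varepsilon}Le^{\phi/\varepsilon}=\varepsilon^{-1}H(x,\nabla\phi)+O(1).\tag{7}$$

The error depends only on bounds for $\nabla\phi$ and $\nabla^2\phi$ within one jump of $x$.

Let $U^+$ be the function of Lemma 1 for $M$ or for $\sigma$. By (3) and (7),

$$Le^{U^+/2\varepsilon}\le(C-cU^+/\varepsilon)\,e^{U^+/2\varepsilon}\le C' .$$

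Hence, for any stopping time $\zeta$ not exceeding the exit time from a small neighbourhood,

$$\mathbb E_xe^{U^+(X_\zeta)/2\varepsilon}\le e^{U^+(x)/2\varepsilon}+C\,\mathbb E_x\zeta .\tag{8}$$

**Lemma 6.** *Let $G$ be a bounded open set whose closure contains no forward orbit of $b$. If $U$ is dominated, then uniformly for $x\in G$,*

$$\mathbb E_xe^{U(X_{\tau_G})/\varepsilon}\le e^{(U(x)+o(1))/\varepsilon}.$$

*Proof.* Let $\varphi_t$ be the flow of $b$. By compactness there are $t_0$ and a smooth $g\ge0$, vanishing on $\overline G$, such that $t_0^{-1}\int_0^{t_0}g\circ\varphi_t\,dt\ge1$ on $\overline G$. The function

$$f=-\int_0^{t_0}(1-t/t_0)\,g\circ\varphi_t\,dt$$

satisfies $b\cdot\nabla f\le-1$ there. After multiplying $f$ by a small positive constant, we have $H(x,\nabla f)<0$ on $\overline G$.

By convexity, the mollification $U_\delta$ of $U$ at scale $\delta$ satisfies $H(x,\nabla U_\delta)\le C\delta$. For $\delta\ll s\ll1$, the function $\phi=(1-s)U_\delta+sf$ is as close to $U$ as we wish, and $H(x,\nabla\phi)<0$ on $\overline G$. By (7), $Le^{\phi/\varepsilon}\le0$ in $G$. Apply optional stopping. ∎

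For a family of functions $u=u_\varepsilon$, define the upper semicontinuous function

$$[u](x)=\limsup_{\varepsilon\to0,\ y\to x}\varepsilon\log|u_\varepsilon(y)| .$$

Let $Q=\{V\le2\beta\varepsilon\}$, where the large constant $\beta$ will be fixed in Lemma 9. Let $\zeta_Q$ be its hitting time. Put

$$h_i(x)=\mathbb P_x(\tau<\zeta_Q,\ X_\tau\in T_i),\qquad h=\sum_ih_i,\qquad\theta(x)=\mathbb E_x(\tau\wedge\zeta_Q).$$

**Lemma 7.**

*(a) $\sup\theta\le e^{o(1)/\varepsilon}$, and $\theta\le C/\varepsilon$ in a fixed neighbourhood of $M$.*

*(b) $[h]\le V-\Delta$ on $\overline{\mathcal W}$, with strict inequality off $K\cup Z$. Moreover, $[h]<0$ on $\mathcal B$.*

*Proof.* Fix a small $\eta>0$. Near $M$, (3) gives $LV\le-cV+C\varepsilon$. For large $\beta$ this is at most $-\varepsilon$ outside $Q$. So, starting from $\{V\le\eta\}$, the mean time to reach $Q\cup\{V\ge2\eta\}$ is at most $\eta/\varepsilon$. By (8),

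$$\mathbb P_x(X\text{ reaches }\{V\ge2\eta\}\text{ before }Q)\le e^{-\eta/3\varepsilon}\qquad\text{if }V(x)\le\eta.\tag{9}$$

Define $h^\eta$ and $\theta^\eta$ like $h$ and $\theta$, with $\{V\le\eta\}$ in place of $Q$. The strong Markov property gives

$$h\le h^\eta+\sup_{V\le\eta}h,\qquad \theta\le\theta^\eta+\sup_{V\le\eta}\theta .$$

Combining these inequalities with (9), we get

$$\sup_{V\le\eta}h\le\sup_{V\le3\eta}h^\eta,\qquad \sup_{V\le\eta}\theta\le 2\eta/\varepsilon+2e^{-\eta/3\varepsilon}\sup\theta^\eta .\tag{10}$$

(a) By (H2), the points whose orbit enters $\{V<\eta\}$ or leaves $\overline D$ form an open dense set. Given $\delta>0$, choose finitely many closed balls in this set such that every point of $\overline D$ is within $\delta$ of one of their centres.

From any point of $D$, the process reaches one of these balls in bounded time with probability at least $e^{-C\delta/\varepsilon}$. In case (J), prescribe a sequence of $O(\delta/\varepsilon)$ jumps. In case (D), use the large deviation lower bound [10] along a straight segment. By (F), the process then reaches $\{V\le\eta\}\cup D^c$ in bounded time with probability tending to one.

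Repeating this attempt gives $\sup\theta^\eta\le C_\delta e^{C\delta/\varepsilon}$. Since $\delta$ is arbitrary, (a) follows from (10).

(b) For small $\delta>0$ let

$$G=\{\eta<V<\Delta,\ \operatorname{dist}(\cdot,Z)>\delta\},\qquad U=\max(C\delta-J,\ V-\Delta-c).\tag{11}$$

Since $\overline G\subset\mathcal B\setminus M$, Lemma 6 applies to $G$.

At points outside $G$ and near $\overline{\mathcal W}$, we have $h^\eta\le e^{U/\varepsilon}$ if $c=c(\delta,\eta)>0$ is small. Indeed, $h^\eta=0$ on $\{V\le\eta\}$, and $U\ge0$ within distance $\delta$ of $Z$. The remaining points have $V\ge\Delta$ and lie near a compact subset of $\mathcal B$, where (F) applies.

By Lemma 6, $[h^\eta]\le U$ on $\overline{\mathcal W}$. By (10),

$$[h]\le\max(C\delta-J,\ V-\Delta-c,\ 3\eta+C\delta-\Delta)\quad\text{on }\overline{\mathcal W}.$$

We have $-J\le V-\Delta$ and $V\ge0$, and both inequalities are strict on $\overline{\mathcal W}\setminus(K\cup Z)$. Taking $\delta$ and $\eta$ small proves the first claim. The second then follows from (F). ∎

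## 5. Sharp estimates for the escape probability

**Lemma 8.** *In a neighbourhood of $\sigma$ we have $h=\tilde h+o(1)$. Locally uniformly on $N_\sigma\cap\{V_1<V<\Delta\}$,*

$$h_i=\mathbf 1_{i=i(\sigma)}\tilde h+O(\varepsilon^\infty)\,e^{(V-\Delta)/\varepsilon}.$$

*Proof.* Write $N=N_\sigma$, fix $j\ge1$, and put

$$u=\big(|h_i-\mathbf 1_{i=i(\sigma)}\tilde h|-\varepsilon^jE\big)_+ .$$

By Lemma 5, $u$ is the maximum of three functions $f$ satisfying $Lf\ge0$ in $N$. Thus $u(x)\le\mathbb E_xu(X_{\tau_G})$ for every open $G\subset N$. Also $u\le C$.

*Step 1: $[u]<0$ on $\sigma$.* Let $Y$ be any neighbourhood of the intersection of $\partial N$ with the local unstable manifold $\{U^+=0\}$. Since $\mathbb E_x\tau_N\le\theta(x)$, inequality (8) and Lemma 7(a) give

$$\mathbb P_x(X_{\tau_N}\notin Y)\le e^{-c/\varepsilon}\quad\text{for }x\text{ close enough to }\sigma.\tag{12}$$

Near the inner part of that intersection, $\ell>0$, and both $\tilde h$ and $h_i$ are exponentially small, the latter by Lemma 7(b). Near the outer part, $\ell<0$, and both $1-\tilde h$ and $h_i-\mathbf 1_{i=i(\sigma)}$ are exponentially small, the latter by (H1) and (F). So $u\le e^{-c/\varepsilon}$ on a suitable $Y$, and Step 1 follows. This also proves the first assertion of the lemma.

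*Step 2: propagation into the well.* Since $V=\Delta$ on $\sigma$, we can choose $\delta>0$ such that $[u]<V-\Delta$ wherever $\operatorname{dist}(\cdot,\sigma)\le\delta$. Let

$$G=N\cap\mathcal W\cap\{\operatorname{dist}(\cdot,\sigma)>\delta\}.$$

On $\overline G$ we have $[u]\le\max([h],-\ell^2/2)$. By Lemma 7(b) and Proposition 2, this is at most $V-\Delta$, with strict inequality off $K$.

So on $\partial G$, the equality $[u]=V-\Delta$ is possible only on $K\cap\partial N$, where $V<V_1$ by (6). By compactness and upper semicontinuity, there is $c>0$ such that

$$[u]\le\max(V_1,V-c)-\Delta\quad\text{on }\partial G .$$

The right side is dominated, so Lemma 6 extends this bound to $G$. Therefore $[u]<V-\Delta$ on $N\cap\{V_1<V<\Delta\}$. Finally, $E\le e^{(V-\Delta)/\varepsilon}$ because $S\ge0$, and $j$ was arbitrary. ∎

The next estimate loses only a power of $\varepsilon$. This is needed because the error in Lemma 4 is $O(\varepsilon^\infty)$ and need not be exponentially small.

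**Lemma 9 (pointwise Agmon estimate).** *If $\beta$ is large enough, then*

$$h\le C\varepsilon^{-\beta}e^{(V-\Delta)/\varepsilon}\quad\text{on }\{V\le V_3\}.$$

*Proof.* Let $O\Subset\Omega$ be an open neighbourhood of $K\cap\{V\le V_3\}$. By Lemmas 7(b) and 8, we have $h\le Ce^{(V-\Delta)/\varepsilon}$ near the compact set

$$(\{V\le V_3\}\setminus O)\cup\{V=V_3\}.$$

On $G=O\cap\{2\beta\varepsilon<V<V_3\}$, consider $\phi=V-\Delta-\beta\varepsilon\log V$. With $t=\beta\varepsilon/V\le1/2$,

$$\nabla\phi=(1-t)\nabla V,\qquad\nabla^2\phi=(1-t)\nabla^2V+t\,\frac{\nabla V\otimes\nabla V}{V}.$$

Both are bounded independently of $\beta$. This remains true within one jump of $G$, where $t\le1$.

By (3) and $|\nabla V|^2\asymp V$, we have $H(x,\nabla\phi)\le-c\beta\varepsilon$ in $G$. Hence (7) gives

$$Le^{\phi/\varepsilon}\le(C-c\beta)\,e^{\phi/\varepsilon},$$

with $c$ and $C$ independent of $\beta$. Fix $\beta$ so that the right side is negative.

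At every exit point from $G$, either $h=0$ or $h\le Ce^{(V-\Delta)/\varepsilon}\le C'e^{\phi/\varepsilon}$. Optional stopping gives $h\le C'V^{-\beta}e^{(V-\Delta)/\varepsilon}$ in $G$. Since $h=0$ on $Q$, the lemma follows. ∎

## 6. Mixing near the attractor

**Lemma 10.** *There are constants $R$ and $C_0$ with the following property. Put $Q'=\{V\le2R\varepsilon|\log\varepsilon|\}$. If $Lw=-\alpha$ in $D$ for a constant $\alpha\ge0$, then*

$$\operatorname{osc}_Qw\le(1-\varepsilon^{C_0})\operatorname{osc}_{Q'}w+C\alpha .$$

*Proof.* Run independent copies $X,X'$ from points $x,x'\in Q$. Let $\mathbf L$ and $\mathbf b_\varepsilon$ be the generator and the drift of the pair. When $\varepsilon|\nabla\phi|$ is small enough,

$$e^{-\phi}\mathbf Le^\phi\ge\mathbf b_\varepsilon\cdot\nabla\phi+c\varepsilon|\nabla\phi|^2-C\varepsilon\|\nabla^2\phi\|,\tag{13}$$

where the last norm is a supremum over one jump. In case (J) this follows from $e^{t+s}-1\ge t+t^2/4-3|s|$ for $|t|\le1$. In case (D) it is immediate.

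By (8), for any fixed $R$,

$$\mathbb P\big(X\text{ or }X'\text{ leaves }\{V<R\varepsilon|\log\varepsilon|\}\text{ by time }2\varepsilon^{-2}\big)\le C\varepsilon^{R/2-2}.\tag{14}$$

*Step 1.* Put $r_\varepsilon=C\sqrt{\varepsilon|\log\varepsilon|}$ with $C$ large. We claim that, with probability at least $1/2$, the copies come within distance $r_\varepsilon$ by time $\varepsilon^{-2}$. If $n=0$, this holds at time zero.

Suppose that $M$ is a cycle of period $t_M$. Extend its time parameter to a neighbourhood, and correct the extension by Lemma 3(a). This gives a smooth phase $\Theta$ with values in $\mathbb R/t_M\mathbb Z$ and $b\cdot\nabla\Theta=1$.

Let $\vartheta\in[0,t_M)$ be the initial phase difference of the copies, and follow its real lift in time. Since $\mathbf b_\varepsilon\cdot\nabla\vartheta=O(\varepsilon)$, inequality (13) gives $\mathbf Le^{\nu\vartheta}\ge\varepsilon e^{\nu\vartheta}$ for a large constant $\nu$. So the exit time of $\vartheta$ from $(0,t_M)$, stopped if a copy leaves the neighbourhood, has mean $O(1/\varepsilon)$. At that exit time the phases agree up to $O(\varepsilon)$. The claim follows from (14) with $R=6$.

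*Step 2.* Write $r$ for the distance between the two points, and put

$$\psi(r)=(\varepsilon/r)^\nu e^{-\nu r^2/2\varepsilon},\qquad q=1/r+r/\varepsilon .$$

Consider the region $R_0\varepsilon\le r\le2r_\varepsilon$. For $\phi=\log\psi$ we have there

$$|\nabla\phi|^2=2\nu^2q^2,\qquad\|\nabla^2\phi\|\le C\nu q^2,\qquad|\mathbf b_\varepsilon\cdot\nabla\phi|\le C\nu rq\le C\nu\varepsilon q^2 .$$

Choose $\nu$ large, and then $R_0$ so large that (13) applies. Since $\varepsilon q^2\ge4$, we obtain $\mathbf L\psi\ge\psi$ in this region.

Start the pair at a distance between $R_0\varepsilon$ and $r_\varepsilon$. Stop the submartingale $e^{-t}\psi$ on leaving the region or at time $\varepsilon^{-2}$. Since $\psi\le1$ up to that time,

$$\psi(r_\varepsilon)\le\mathbb P(r\le R_0\varepsilon\text{ at some time}\le\varepsilon^{-2})+\psi(2r_\varepsilon)+e^{-1/\varepsilon^2}.$$

Now $\psi(2r_\varepsilon)\le\psi(r_\varepsilon)/2$, and $\psi(r_\varepsilon)$ is bounded below by a power of $\varepsilon$.

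Together with Step 1, this shows that the original copies come within $R_0\varepsilon$ by time $2\varepsilon^{-2}$ with probability at least $2\varepsilon^{C_1}$, for some $C_1$. Now choose $R$ large in (14). With probability at least $\varepsilon^{C_1}$, they do so before either leaves $\{V<R\varepsilon|\log\varepsilon|\}$.

*Step 3.* For $y,y'$ in that set with $|y-y'|\le R_0\varepsilon$,

$$|w(y)-w(y')|\le(1-c)\operatorname{osc}_{Q'}w+C\alpha .$$

In case (J), this holds because the chain goes from $y'$ to $y$ in a bounded number of jumps with probability at least $c$. In case (D), rescale by $\varepsilon$. By Harnack's inequality, the exit distributions from the ball of radius $2R_0\varepsilon$ about $y$, started at $y$ and at $y'$, are comparable. In both cases Dynkin's formula gives the bound.

Finally, $w(X_t)-w(X'_t)$ is a martingale while both copies are near $M$. Stop it when the copies come within $R_0\varepsilon$, when one leaves $\{V<R\varepsilon|\log\varepsilon|\}$, or at time $2\varepsilon^{-2}$. This gives

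$$|w(x)-w(x')|\le(1-c\varepsilon^{C_1})\operatorname{osc}_{Q'}w+C\alpha .\qquad∎$$

## 7. Proof of Theorem A

### 7.1 The flux

Write $(f,g)=\varepsilon^d\sum_{\varepsilon\mathbb Z^d}fg$ in case (J), and $(f,g)=\int fg\,dx$ in case (D).

As in [8, 14], we replace sums by integrals using Poisson summation. Let $g$ be smooth in $(x,\varepsilon)$ with compact support, and let $f\ge0$ be smooth near that support. Then $|\nabla f|^2\le Cf$ on the support, so the derivatives of order $j$ of $ge^{-f/\varepsilon}$ are $O(\varepsilon^{-j/2})$. Hence

$$\varepsilon^d\sum_{\varepsilon\mathbb Z^d}ge^{-f/\varepsilon}=\int ge^{-f/\varepsilon}dx+O(\varepsilon^\infty).\tag{15}$$

On $\Omega\cap N_\sigma$ define

$$\bar v=\int_0^1H_p(x,\nabla V-s\nabla S)\,ds .$$

Then $\bar v\cdot\nabla S=H(x,\nabla V)-H(x,-\ell\nabla\ell)=0$. On $K$ we have $\nabla S=0$, so $\bar v=v=v_\sigma$ there, and

$$\operatorname{div}\bar v=\operatorname{tr}H_{xp}+\operatorname{tr}\big(H_{pp}(\nabla^2V-\tfrac12\nabla^2S)\big)=F-F_\sigma .$$

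The transport equations for $A$ and $B$ now give

$$\operatorname{div}(AB\bar v)=0\quad\text{on }K\cap N_\sigma .\tag{16}$$

The flow of $\bar v/(\bar v\cdot\nabla V)$ defines coordinates $(y,t)\in\Sigma_\sigma\times(-\delta,\delta)$ in which $V=V_2+t$ and $S=S(y)$. Take $\delta$ so small that these boxes lie in $N_\sigma\cap\{V_1<V<V_3\}$. Together they contain $K\cap\{|V-V_2|<\delta\}$. Write $dx=\mathcal J\,dy\,dt$, so that $\mathcal J(y,0)=1/|\nabla V|$. By (16),

$$AB\,(v\cdot\nabla V)\,\mathcal J\ \text{ is independent of }t\text{ when }S(y)=0.\tag{17}$$

Choose $\chi=\chi_0(V)\chi_1$. Here $\chi_0$ is smooth, equals $1$ below $V_2-\delta/2$ and vanishes above $V_2+\delta/2$. The function $\chi_1\in C_c^\infty(\Omega)$ equals $1$ near $K\cap\{V\le V_3\}$. Put

$$\Psi=L^*(\chi\mu)=(2\pi\varepsilon)^{(n-d)/2}\,\omega(x,\varepsilon)\,e^{-V/\varepsilon}.$$

By (4), $\omega$ is smooth and $\omega(\cdot,0)=-A\,v\cdot\nabla\chi$. By Lemma 4, $\omega=O(\varepsilon^\infty)$ away from $\operatorname{supp}\nabla\chi$. By Lemma 4 and (15), $(\chi\mu,1)=1+O(\varepsilon^\infty)$.

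**Lemma 11.** *There are functions $m_\sigma$ as in Theorem A such that*

$$(\Psi,h_i)=\sum_{i(\sigma)=i}k_\sigma+O(\varepsilon^\infty)e^{-\Delta/\varepsilon}.$$

*Proof.* Let $\chi_2$ be a smooth cutoff, compactly supported in the boxes and equal to $1$ near $K\cap\{|V-V_2|\le\delta/2\}$.

The contribution of $(1-\chi_2)\Psi$ is $O(\varepsilon^\infty)e^{-\Delta/\varepsilon}$. Near $K$, this follows from $(1-\chi_2)\omega=O(\varepsilon^\infty)$ and Lemma 9. Away from $K$, it follows from the strict inequality in Lemma 7(b).

In the box at $\sigma$, Lemmas 8 and 5 allow us to replace $h_i$ by $\mathbf 1_{i=i(\sigma)}B_\varepsilon E$. Apply (15) with $f=S$, and integrate in $t$. The result is (1), with

$$m_\sigma(y,\varepsilon)=\int\chi_2\,\omega\,B_\varepsilon\,\mathcal J\,dt .$$

If $S(y)=0$, then by (17),

$$m_\sigma(y,0)=-\int\chi_0'(V_2+t)\,AB\,(v\cdot\nabla V)\,\mathcal J\,dt=AB\,\frac{v\cdot\nabla V}{|\nabla V|}(y).\qquad∎$$

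An instanton exists, $m_\sigma$ is positive near the zeros of $S$, and $S$ grows at most quadratically away from them. Therefore

$$k\ge c\,\varepsilon^{n/2}e^{-\Delta/\varepsilon}.\tag{18}$$

### 7.2 Mean exit time and exit probabilities

For constants $\alpha\ge0$ and $f_i$, let

$$w(x)=\mathbb E_x\Big(\alpha\tau+\sum_if_i\mathbf 1_{X_\tau\in T_i}\Big).$$

Then $Lw=-\alpha$ in $D$. Let $w_0$ be the value of $w$ at some state in $Q$, and put

$$\mathcal E=\alpha+e^{-\Delta/\varepsilon}\max_i|f_i-w_0| .$$

The strong Markov property gives

$$w-w_0=\sum_i(f_i-w_0)h_i+\mathcal R,\qquad \mathcal R(x)=\alpha\theta(x)+\mathbb E_x\big[w(X_{\zeta_Q})-w_0;\ \zeta_Q<\tau\big].\tag{19}$$

The last expectation lies between $\inf_Q(w-w_0)$ and $\sup_Q(w-w_0)$, since that interval contains $0$. Lemmas 7(a) and 9 therefore give

$$\operatorname{osc}_{Q'}w\le\operatorname{osc}_Qw+\varepsilon^{-C}\mathcal E .$$

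By Lemma 10, $\operatorname{osc}_Qw\le\varepsilon^{-C'}\mathcal E$. Consequently $|\mathcal R|\le\varepsilon^{-C''}\mathcal E$ near $M$, and $|\mathcal R|\le e^{o(1)/\varepsilon}\mathcal E$ everywhere.

The function $\Psi$ is $O(\varepsilon^\infty)$ near $M$ and exponentially small away from $M$. Hence $(\Psi,\mathcal R)=O(\varepsilon^\infty)\mathcal E$. On the other hand,

$$(\Psi,w-w_0)=(\chi\mu,Lw)=-\alpha(1+O(\varepsilon^\infty)).$$

Inserting (19) and using Lemma 11, we obtain

$$\alpha+\sum_\sigma(f_{i(\sigma)}-w_0)\,k_\sigma=O(\varepsilon^\infty)\,\mathcal E .\tag{20}$$

Take $\alpha=1$ and all $f_i=0$. By (18), equation (20) becomes $1-kw_0=O(\varepsilon^\infty)(1+kw_0)$. So $kw_0=1+O(\varepsilon^\infty)$, and (19) gives

$$k\,\mathbb E_x\tau=1-h(x)+O(\varepsilon^\infty)\quad\text{uniformly in }x.\tag{21}$$

On compact subsets of $\mathcal B$, $h$ is exponentially small. This proves the formula for the mean.

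Now take $\alpha=0$, one $f_i$ equal to $1$, and the others equal to $0$. Then (18), (19) and (20) give assertion 2.

### 7.3 Exponential law and principal eigenvalue

Fix a small $\eta>0$ and put $Y=\{V<2\eta\}$. An *ascent* begins when $X$ visits $\{V\le\eta\}$ and ends when $X$ next leaves $Y$. The next ascent begins at the following visit to $\{V\le\eta\}$.

By (8), each ascent has conditional mean duration at least $e^{\eta/2\varepsilon}$. By (21), the mean number of ascents before $\tau$ is therefore at most $2e^{-\eta/2\varepsilon}/k$. Each of the remaining intervals of $[0,\tau]$ has conditional mean length at most $\sup\theta\le e^{o(1)/\varepsilon}$. So the mean time spent outside $Y$ is $O(e^{-c/\varepsilon})/k$.

Let $\mathsf Gf(x)=\mathbb E_x\int_0^\tau f(X_t)\,dt$. We have shown that

$$\mathsf G1\le\frac{1+\delta_\varepsilon}{k}\ \text{ everywhere},\qquad \mathsf G\mathbf 1_Y\ge\frac{1-\delta_\varepsilon}{k}\ \text{ on }Y,$$

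with $\delta_\varepsilon=O(\varepsilon^\infty)$. The lower bound also holds on any given compact subset of $\mathcal B$. For $x$ in that subset, positivity of $\mathsf G$ gives, for all $j\ge1$,

$$(1-\delta_\varepsilon)^j\le k^j\,\mathsf G^j1(x)\le(1+\delta_\varepsilon)^j .$$

Since $\mathbb E_x\tau^j=j!\,\mathsf G^j1(x)$, the moments of $k\tau$ converge to those of the exponential law. The upper bound holds for all $x$, so the spectral radius of $\mathsf G$ is $(1+O(\varepsilon^\infty))/k$. Its reciprocal is the principal eigenvalue. This completes assertion 1.

### 7.4 Exit from the basin

Let $N'$ be a small neighbourhood of $Z$ on which $h=\tilde h+o(1)$. We first show that $X_{\tau_{\mathcal B}}\in N'$ with probability tending to one. Put

$$g(x)=\mathbb P_x(\tau_{\mathcal B}<\zeta_Q,\ X_{\tau_{\mathcal B}}\notin N').$$

By (F) and (9), $[g]<0$ on $\mathcal B$.

The same holds on $Z$. To see this, apply (12) to a tube compactly contained in $N'$. If the process leaves the tube near the outer half of the unstable manifold, it has already left $\mathcal B$ inside $N'$. If it leaves near the inner half, we use $[g]<0$ on $\mathcal B$.

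So $[g]\le-2c_0$ on $\overline{\mathcal W}$ for some $c_0>0$. Define $g^\eta\le g$ by replacing $Q$ with $\{V\le\eta\}$. Apply Lemma 6 to the set $G$ in (11), with $\delta$ small and $U=V-\Delta-c_0$. At the end of an ascent this gives

$$g^\eta\le e^{(2\eta-\Delta-c_0+o(1))/\varepsilon}.$$

The mean number of ascents is at most $2/k$. For $\eta<c_0/2$, the claim follows from (18), with (F) covering the time before the first ascent.

At an exit point in $N'$ we have $\ell=O(\varepsilon)$, so $h=1/2+o(1)$. Now use (21) on both sides of

$$\mathbb E_x\tau=\mathbb E_x\tau_{\mathcal B}+\mathbb E_x\big[\mathbb E_{X_{\tau_{\mathcal B}}}\tau\big].$$

This gives assertion 3 and completes the proof of Theorem A. ∎

## 8. The explicit prefactor

**Proof of Theorem B.** Since $S$ is invariant under the flow of $\bar v$, the rank of $\nabla^2S$ is constant along an instanton near $\sigma$. If all instantons are nondegenerate, the zero set of $S$ in $\Sigma_\sigma$ is compact and discrete, hence finite.

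Laplace's method in (1) gives the complete expansion, with

$$\kappa_\rho=\frac{AB\;v\cdot\nabla V}{2\pi\,|\nabla V|\sqrt{\det(\nabla^2S|_{T\Sigma_\sigma})}}$$

evaluated where $\rho$ crosses $\Sigma_\sigma$. By (17) and the invariance of $S$, this number does not depend on the level $V_2$.

Along $\rho$ we have $\nabla V=-\ell\nabla\ell$ and $\nabla^2S\,\dot\rho=0$. In particular $\det\nabla^2S=0$, and $\nabla\ell$ is normal to $\Sigma_\sigma$. The formula for a rank-one perturbation of a determinant gives

$$\det(\nabla^2V+\ell\nabla^2\ell)=\det(\nabla^2S-\nabla\ell\otimes\nabla\ell)=-|\nabla\ell|^2\det(\nabla^2S|_{T\Sigma_\sigma}).\tag{22}$$

Thus, for every large $t$,

$$\kappa_\rho=\frac{AB\,|v\cdot\nabla\ell|}{2\pi\sqrt{|\det(\nabla^2V+\ell\nabla^2\ell)|}}(\rho_t).$$

On $\{H=0\}$ we have $p\cdot H_p=\frac12H_{pp}(x,0)p\cdot p+O(|p|^3)$. Taking $p=-\ell\nabla\ell$ gives $|v\cdot\nabla\ell|=\lambda\ell+O(\ell^2)$ along $\rho$. Since $\ell B\to1$, formula (2) follows.

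For the last assertion, fix an instanton $\rho$. Choose a smooth $\psi\ge0$ that is supported near $\{V=V_2\}$, vanishes on $\rho$, and satisfies $\psi\ge\operatorname{dist}(\cdot,\rho)^2$ in a neighbourhood of that level set.

In case (D), replace $a$ by $a-\delta\psi\,\mathrm{Id}$. In case (J), choose $c_\gamma>0$ with $\sum c_\gamma\gamma=0$, which is possible by the semigroup assumption, and replace $r_\gamma$ by $r_\gamma-\delta\psi c_\gamma$.

The drift is unchanged. The Hamiltonian decreases by $\delta\psi(x)$ times a function of $p$ that is positive for $p\ne0$. So $\Lambda_\delta\ge\Lambda$, with equality where $\psi=0$. Also $\Lambda_\delta\ge\Lambda+c\delta\psi$ on compact sets of pairs $(x,\dot x)$ with $\dot x\neq b(x)$.

It follows that $\Delta$ is unchanged, the new set $Z$ is a union of some of the old saddles, and $\rho$ is the only instanton. By Proposition 2, the new quasipotential $V_\delta$ is smooth near $\rho$.

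Let $y$ be near a late point of $\rho$. The new calibrated curve ending at $y$ passes the level $V_2$ at a distance from $\rho$ comparable to $\operatorname{dist}(y,\rho)$. Hence $V_\delta(y)\ge V(y)+c_\delta\operatorname{dist}(y,\rho)^2$. The function $\ell$ is unchanged near $\sigma$, so $S_\delta\ge c_\delta\operatorname{dist}(\cdot,\rho)^2$ near that point. Thus $\rho$ is nondegenerate. ∎

**Proof of Corollary C.** Since $\ell(\rho_t)\to0$, the left side of (22) tends to $\det H_\star\ne0$. Identity (22) does not require nondegeneracy, so it shows that $\rho$ is nondegenerate.

The quadratic part of $H(x,-\ell\nabla\ell)=0$ at $s$ gives $Db(s)^{\mathsf T}\nabla\ell=\lambda(s)\nabla\ell$. Hence $\lambda(s)=\lambda_+$. Finally,

$$A(\rho_t)=\sqrt{\det\nabla^2V(x_0)}\,\exp\Big(-\int_{-\infty}^tF(\rho_u)\,du\Big).$$

The limit (2) is finite and positive, so this integral converges as $t\to\infty$. Substitution into Theorems A and B gives the formula. ∎

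**Transition times in the whole space.** Let $T_1$ be a closed neighbourhood of a second attractor. Suppose that a smooth proper function $\Phi\ge0$ satisfies $L\Phi\le-1$ outside a fixed compact set, for all small $\varepsilon$. Take $R$ large, and put $T_2=\{\Phi\ge R\}$ and $D=(T_1\cup T_2)^c$. Assume (H1) and (H2), with every saddle leading to $T_1$.

By Theorem A, exit through $T_2$ has probability $O(\varepsilon^\infty)$. From such an exit point, the mean time to reach $T_1\cup\{V\le\eta\}$ is at most $e^{o(1)/\varepsilon}$. This follows from the proof of Lemma 7(a), because $\Phi$ bounds the mean return time to the compact set between attempts.

Summing over successive returns shows that the mean hitting time of $T_1$ in the whole space is also $k^{-1}(1+O(\varepsilon^\infty))$. This is the transition time considered in [4].

## References

1. N. Berglund, *An Eyring–Kramers law for slowly oscillating bistable diffusions*, arXiv:2007.08443.
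2. N. Berglund, B. Gentz, *On the noise-induced passage through an unstable periodic orbit II: General case*, SIAM J. Math. Anal. 46 (2014).
3. J.-F. Bony, D. Le Peutrec, L. Michel, *Eyring–Kramers law for Fokker–Planck type differential operators*, arXiv:2201.01660.
4. F. Bouchet, J. Reygner, *Generalisation of the Eyring–Kramers transition rate formula to irreversible diffusion processes*, Ann. Henri Poincaré 17 (2016).
5. A. Bovier, M. Eckhoff, V. Gayrard, M. Klein, *Metastability in stochastic dynamics of disordered mean-field models*, Probab. Theory Related Fields 119 (2001); *Metastability in reversible diffusion processes I*, J. Eur. Math. Soc. 6 (2004).
6. M. V. Day, *On the exponential exit law in the small parameter exit problem*, Stochastics 8 (1983).
7. M. V. Day, T. A. Darden, *Some regularity results on the Ventcel–Freidlin quasi-potential function*, Appl. Math. Optim. 13 (1985).
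8. G. Di Gesù, *Spectral analysis of discrete metastable diffusions*, Comm. Math. Phys. 402 (2023).
9. A. Fathi, *Weak KAM Theorem in Lagrangian Dynamics*, lecture notes.
10. M. I. Freidlin, A. D. Wentzell, *Random Perturbations of Dynamical Systems*, 3rd ed., Springer, 2012.
11. B. Helffer, M. Klein, F. Nier, *Quantitative analysis of metastability in reversible diffusion processes via a Witten complex approach*, Mat. Contemp. 26 (2004).
12. B. Helffer, J. Sjöstrand, *Multiple wells in the semi-classical limit I*, Comm. Partial Differential Equations 9 (1984).
13. M. Klein, E. Rosenberger, *Agmon-type estimates for a class of difference operators*, Ann. Henri Poincaré 9 (2008).
14. M. Klein, E. Rosenberger, *Tunneling for a class of difference operators: complete asymptotics*, arXiv:1706.06315.
15. C. Landim, M. Mariani, I. Seo, *Dirichlet's and Thomson's principles for non-selfadjoint elliptic operators with application to non-reversible metastable diffusion processes*, Arch. Ration. Mech. Anal. 231 (2019).
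16. C. Landim, I. Seo, *Metastability of non-reversible random walks in a potential field, the Eyring–Kramers transition rate formula*, arXiv:1605.01009.
17. J. Lee, I. Seo, *Non-reversible metastable diffusions with Gibbs invariant measure I: Eyring–Kramers formula*, arXiv:2008.08291.
18. D. Le Peutrec, L. Michel, *Sharp spectral asymptotics for nonreversible metastable diffusion processes*, Probab. Math. Phys. 1 (2020).
19. D. Le Peutrec, L. Michel, B. Nectoux, *Eyring–Kramers formula for the mean exit time of non-Gibbsian elliptic processes: the non characteristic boundary case*, arXiv:2509.17678.
20. R. S. Maier, D. L. Stein, *Oscillatory behavior of the rate of escape through an unstable limit cycle*, Phys. Rev. Lett. 77 (1996).
21. R. S. Maier, D. L. Stein, *Limiting exit location distributions in the stochastic exit problem*, SIAM J. Appl. Math. 57 (1997).
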